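\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{The law of mass action for reacting Brownian particles\\ in the diffusion-limited regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\textbf{Abstract:}
We consider Brownian particles of countably many species on the torus of dimension $d\geq3$. They undergo an arbitrary network of unimolecular and bimolecular reactions with bounded rates and at most two products. Two particles react at rate of order $\e^{-2}$ when their distance is at most $\e$, and the number of particles is of order $\e^{2-d}$. We prove that, as $\e\to0$, the empirical measure converges for all times to the solution of a reaction-diffusion system with mass action kinetics. Its rate constants are given by a two-body problem and include the effect of geminate recombination. Earlier derivations in this regime concern annihilation and coagulation. Here binding may be reversible, particles may multiply, and neither detailed balance nor any ordering of the diffusivities is assumed. The proof averages out the relative position of close pairs in the correlation function evolution of an auxiliary dynamics, and compares this dynamics with the original one by means of a Lyapunov function.
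\end{quote}

\section{Introduction}

\subsection{General introduction}
Reaction-diffusion equations with mass action kinetics are a basic tool of chemistry, cell biology and ecology. The microscopic picture behind them goes back to Smoluchowski \cite{Smo17}: molecules perform Brownian motions and react when they are close. The version in which a close pair reacts at a finite rate is known as the Doi model \cite{Doi76} and is widely used in simulations (see \cite{EC09}).

A reaction is diffusion-limited when a single encounter leads to it with a probability of order one. Particles are then strongly correlated at exactly the distances at which they react. Reactants deplete their own neighbourhood, and two products of one reaction may react with each other before they separate. The second effect is called geminate recombination. The physical theory of these effects is well developed (see \cite{AS90,GS13}). The purpose of this paper is to derive the macroscopic equations rigorously, for general networks and for all times.

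\subsection{The model}
Let $\T=\R^d/\mathbb{Z}^d$ with $d\geq3$, let $B$ be the closed unit ball of $\R^d$, and write $B(x,r)$ for closed balls in $\T$. Let $I$ be a finite or countable set of species. A configuration $\gamma$ is a finite counting measure on $\T\times I$, and $|\gamma|$ is its number of particles. An extra symbol $\dagger$ stands for the absence of a particle, so that $\delta_{x,\dagger}=0$. Primed indices range over $I\cup\{\dagger\}$.

For $\e>0$ let $(\gamma_t)_{t\geq0}$ be the Markov process with generator
\begin{align*}
(L_\e F)(\gamma)&=\sum_{(x,i)\in\gamma}D_i\Delta_xF(\gamma)\\
&+\sum_{(x,i)\in\gamma}\sum_{i',j'}\kappa_i^{i'j'}\int_B\Big(F(\gamma-\delta_{x,i}+\delta_{x,i'}+\delta_{x+\e z,j'})-F(\gamma)\Big)\beta_i^{i'j'}(dz)\\
&+\frac1{2\e^2}\sum^{\neq}_{(x,i),(y,j)\in\gamma}\sum_{i',j'}V_{ij}^{i'j'}\Big(\frac{y-x}{\e}\Big)\Big(F(\gamma-\delta_{x,i}-\delta_{y,j}+\delta_{x,i'}+\delta_{y,j'})-F(\gamma)\Big).
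\end{align*}
Here $\sum^{\neq}$ runs over ordered tuples of distinct particles. The second line describes the reactions $i\to i'+j'$, and the third line the reactions $i+j\to i'+j'$, whose products take the places of the reactants. The number of particles will be of order
\begin{equation}\label{eq:N}
N:=\e^{2-d},
\end{equation}
so that a particle has of order one encounters per unit time. This is the diffusion-limited, or Boltzmann--Grad, regime.

\subsection{Assumptions}
Let $\X=C(\T;\ell^1(I))$. For $\varphi\in C_b(\T\times I)$ and $u\in\X$ put $\langle\varphi,\gamma\rangle=\int\varphi\,d\gamma$ and $\langle\varphi,u\rangle=\sum_i\int\varphi(x,i)u_i(x)dx$. We write $N^{-1}\gamma\to u$ if $N^{-1}\langle\varphi,\gamma\rangle\to\langle\varphi,u\rangle$ in probability as $\e\to0$, for all such $\varphi$. We impose three conditions throughout.
\begin{enumerate}
\item[(D)] $0<D_-\leq D_i\leq D_+<\infty$ for all $i\in I$.
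\item[(R)] $\kappa_i^{i'j'}\geq0$, and the $\beta_i^{i'j'}$ are probability measures on $B$. The functions $V_{ij}^{i'j'}\geq0$ are measurable, vanish outside $B$, and satisfy $V_{ij}^{i'j'}(z)=V_{ji}^{j'i'}(-z)$. The total rates are bounded:
\[
\kappa_i:=\sum_{i',j'}\kappa_i^{i'j'}\leq\overline\kappa,\qquad V_{ij}:=\sum_{i',j'}V_{ij}^{i'j'}\leq\overline V .
\]
\item[(I)] $N^{-1}\gamma_0\to u_0$ for some $0\leq u_0\in\X$. Moreover, there is a constant $C_0$ such that the $n$-th factorial moment measure of the positions of $\gamma_0$ has a density bounded by $(C_0N)^n$, for all $n$ and $\e$.
\end{enumerate}
Condition (I) holds for the Poisson process with intensity $Nu_0$. By (R), $|\gamma_t|$ is dominated by a Yule process of rate $\overline\kappa$. Hence there is no explosion, and all moments of $N^{-1}|\gamma_t|$ are bounded on bounded time intervals.

\begin{Example}
Condition (R) covers reversible binding $A+B\rightleftharpoons C$, exchange reactions $A+B\rightleftharpoons C+D$, the enzyme mechanism $E+S\rightleftharpoons ES\to E+P$, logistic growth $A\rightleftharpoons2A$, predator-prey and epidemic models, and discrete coagulation with binary fragmentation and bounded coefficients.
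\end{Example}

\subsection{Kinetic limits and correlation functions}
Reaction-diffusion equations have been derived in several regimes in which a single encounter rarely leads to a reaction. These include lattice systems with fast stirring \cite{DFL86}, mean-field limits \cite{LLN20,IMS22,ILS26}, moderate interactions \cite{Oel89,GKO04} and local interactions \cite{FH21}. There the short-range correlations vanish in the limit.

In the regime \eqref{eq:N} they do not. Lang and Nguyen \cite{LN80} treated coalescing spheres of fixed radius and diffusivity by an expansion of correlation functions, and Sznitman \cite{Szn87} treated annihilating spheres. Hammond and Rezakhanlou \cite{HR07} derived the Smoluchowski coagulation equation, under a hypothesis which restricts how the diffusivity may grow with the mass (see also \cite{YRH09} and the survey \cite{Ham17}). With fragmentation we know only of the equilibrium fluctuation theorem of \cite{RR10} in the plane. To our knowledge the non-equilibrium limit has been open even for $A+B\rightleftharpoons C$. The obstacle is the lack of a priori bounds. The estimates in \cite{LN80,Szn87,HR07} use that reactions only remove or merge particles.

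We start from the method of Friesen and Kondratiev \cite{FK17}, who proved stochastic averaging for a spatial population in a fast environment. They split the operator of the hierarchy into two parts. The first carries the singular dependence on $\e$ and generates contractions. The second obeys an Ovsyannikov-type estimate uniformly in $\e$. The averaging limit is taken term by term in the resulting series, and is continued in time by a Ruelle bound which comes from discarding negative terms. We apply this scheme with the relative position of a close pair as the fast variable.

In \cite{FK17}, following \cite{KK18}, the Ruelle bound rests on a stability condition: the clustering caused by births is absorbed by competition. A general network has no such property, as the reaction $A\to B+B$ with inert $B$ shows. Moreover, the quadratic gain terms have the wrong sign to be discarded.

\subsection{Aim of this work}
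We therefore introduce an auxiliary dynamics. Time is divided into steps of length $h$, and the products of a reaction interact only with each other until the end of the current step. This keeps geminate recombination, while the remaining particles see only losses. We solve the following problems.
\begin{enumerate}
\item[(i)] Prove a Ruelle bound for the auxiliary dynamics on any time interval, uniformly in $\e$.
\item[(ii)] Find its limit as $\e\to0$ by averaging.
\item[(iii)] Show that it differs from the original dynamics by $O(hN)$ particles.
\end{enumerate}
The constant in (i) deteriorates rapidly as $h\to0$, so the main point in (iii) is to obtain a growth rate that does not depend on it. Together, (i)--(iii) give the kinetic limit of $\gamma_t$.

Allowing one interaction per particle and time step is a familiar device in simulation schemes for the Boltzmann equation \cite{BI89}. The use of It\^o's formula with a pair potential of Newtonian decay is central in \cite{HR07}.

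\subsection{Structure of the work}
Section 2 introduces correlation functions and the two-body problem. Section 3 contains the results. The macroscopic equation is treated in Section 4. Problems (i), (ii) and (iii) occupy Sections 5, 6 and 7, and the kinetic limit is deduced in Section 8.

\section{Correlation functions and the two-body problem}

\subsection{Correlation functions}
Let $\mu$ be a finite measure on configurations. Write $p_a=(x_a,i_a)$, and let $dp$ be Lebesgue measure times counting measure. The rescaled correlation functions of $\mu$ are defined by
\[
\int\sum^{\neq}_{p_1,\dots,p_n\in\gamma}F(p_1,\dots,p_n)\,\mu(d\gamma)=N^n\int F\,k^{(n)}\,dp_1\cdots dp_n,\qquad F\geq0,
\]
and $k^{(0)}$ is the total mass of $\mu$. An estimate $k^{(n)}\leq A^n$ is called a Ruelle bound.

\begin{Remark}\label{rem:weak}
Suppose that only finitely many species occur, that $N^{-1}\gamma\to u$, and that $\|k^{(n)}\|_\infty$ stays bounded as $\e\to0$ for each $n$. Then $k^{(n)}\to u^{\otimes n}$ weakly$^*$ in $L^\infty$. Indeed, all moments of $N^{-1}|\gamma|$ are bounded, so $\E\prod_aN^{-1}\langle\varphi_a,\gamma\rangle\to\prod_a\langle\varphi_a,u\rangle$. The diagonal terms contribute $O(N^{-1})$, and products of continuous functions span a dense subspace of $L^1$.
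\end{Remark}

\subsection{The two-body problem}
Consider two particles alone in $\R^d$, in microscopic units. While their species are $(i,j)$, their relative position $Z$ has generator $(D_i+D_j)\Delta$, and the species jump to $(i',j')$ at rate $V_{ij}^{i'j'}(Z)$. Once one of them is $\dagger$ there are no more jumps. Since $Z$ is a time-changed Brownian motion and $d\geq3$, only finitely many jumps occur. For the process started from $(z,i,j)$ let
\begin{align*}
\psi_{ij}(z)&=\text{the probability that no jump occurs},\\
\nu_l(z,i,j)&=\text{the expected number of particles whose final species is }l\in I .
\end{align*}
Thus $\psi_{ij}(z)=\E_z\exp(-\int_0^\infty V_{ij}(Z_s)ds)$, with the species held fixed, and $\sum_l\nu_l\leq2$. Put $K_{ij}=\int V_{ij}\psi_{ij}\,dz$ and define $Q=Q^+-Q^-$ by
\begin{align}
Q_l^-(u)&=\kappa_lu_l+\sum_jK_{lj}u_lu_j,\label{eq:Qminus}\\
Q_l^+(u)&=\sum_{i,i',j'}\kappa_i^{i'j'}u_i\int\nu_l(z,i',j')\beta_i^{i'j'}(dz)\notag\\
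&\quad+\frac12\sum_{i,j,i',j'}u_iu_j\int V_{ij}^{i'j'}(z)\psi_{ij}(z)\nu_l(z,i',j')\,dz .\label{eq:Qplus}
\end{align}
By (R), the maps $Q^\pm:\X\to\X$ are Lipschitz on bounded sets, and
\begin{equation}\label{eq:mass}
\sum_lQ_l(u)\leq\overline\kappa\sum_lu_l,\qquad u\geq0 .
\end{equation}

\subsection{A pair potential}
Fix a smooth $\chi:\R^d\to[0,1]$ which equals one on $\frac12B$ and vanishes outside $B$. For $2\e\leq\delta\leq\frac14$ define on $\T$
\[
G(x)=\Big(\frac{2\e^2}{\e^2+|x|^2}\Big)^{\frac{d-2}2}\chi(x/\delta),\qquad G^*(x)=\sup_{z\in B}G(x+\e z).
\]
The first factor of $G$ is superharmonic. Hence, with $C$ depending only on $d$,
\begin{equation}\label{eq:G}
G\geq\one_{B(0,\e)},\qquad\Delta G\leq\frac{C}{N\delta^d}\one_{B(0,\delta)},\qquad G^*(x)\leq C\Big(1\wedge\frac{\e}{|x|}\Big)^{d-2}\one_{B(0,2\delta)}(x).
\end{equation}
Let $X,Y$ be independent Brownian motions on $\T$ with diffusivities at most $D_+$. It\^o's formula with $\delta=\frac14$ gives
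\begin{equation}\label{eq:hit}
\Pb\big(|X_s-Y_s|\leq\e\text{ for some }s\leq t\big)\leq C(1+D_+t)\Big(\frac{\e}{|X_0-Y_0|}\Big)^{d-2}.
\end{equation}

\section{Statement of the results}

\subsection{Averaged dynamics}
The macroscopic equation is
\begin{equation}\label{eq:RD}
\partial_tu_l=D_l\Delta u_l+Q_l(u),\qquad l\in I .
\end{equation}
Put $(P_tu)_i=e^{tD_i\Delta}u_i$. We equip $\X$ with the norm
\[
\|u\|=\sup_{t\geq0}\sup_{x\in\T}\sum_i\big(e^{tD_i\Delta}|u_i|\big)(x).
\]
The kernel of $e^{tD_i\Delta}$ is at most $(D_+/D_-)^{d/2}$ times that of $e^{tD_+\Delta}$. So this norm is equivalent to the usual one, and $P_t$ is a strongly continuous semigroup of contractions.

\begin{Theorem}\label{th:pde}
For each $0\leq u_0\in\X$, equation \eqref{eq:RD} has a unique mild solution $(u_t)_{t\geq0}$ in $C([0,\infty);\X)$. It is non-negative.
\end{Theorem}

For finitely many species and Neumann boundary conditions this is a theorem of Fellner, Morgan and Tang \cite{FMT20}, which builds on \cite{Kan90} (see also \cite{CGV19}). Section 4 adapts their argument to our setting.

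\subsection{Auxiliary dynamics}
Fix $T>0$ and $h\in(0,1]$ with $T/h$ an integer, and put $t_m=mh$. For $J\subset I$ let $\pi_J$ be the projection of $\X$ onto the components in $J$. Since $\{Q^+(u_t):t\leq T\}$ is compact, we can choose a finite set $J=J(h)$ with
\begin{equation}\label{eq:J}
\|(1-\pi_J)u_0\|\leq h,\qquad\sup_{t\leq T}\|(1-\pi_J)Q^+(u_t)\|\leq h .
\end{equation}
If $I$ is finite, take $J=I$.

\begin{Definition}
The auxiliary process $(\eta_t)_{t\leq T}$ starts from $\gamma_0$ with all particles of species outside $J$ deleted. At the beginning of a step $[t_m,t_{m+1})$ all particles are \emph{fresh}. Particles move as before, and the following rules apply.
\begin{enumerate}
\item[(a)] Reactions whose reactants are all fresh occur at the rates of $L_\e$. They are called \emph{primary}. The products of a primary reaction are not fresh, and form a \emph{family}.
\item[(b)] Two members of one family react with each other at the rates of $L_\e$, and the products stay in the family. No other reactions occur.
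\item[(c)] At time $t_{m+1}$ we delete both members of every family whose members are closer than $\sqrt\e$, and then all particles of species outside $J$. All remaining particles become fresh.
\end{enumerate}
\end{Definition}

From now on $C$ denotes constants which depend only on $d$, $T$ and the data in (D), (R), (I). Constants $C_h$ may also depend on $h$ and $J$. Neither depends on $\e$ or $\delta$. The symbol $o(1)$ refers to $\e\to0$ with $h$ and $\delta$ fixed. Let
\[
M=6d,\qquad r=\e^{1-1/d},\qquad\text{so that}\quad Nr^d=\e\quad\text{and}\quad\e/r\to0 .
\]

\begin{Theorem}\label{th:ruelle}
There is a constant $C_h$ for which the following holds.
\begin{enumerate}
\item[(a)] The correlation functions of $\eta_{t_m}$ satisfy $k^{(n)}\leq C_h^n$ for $n\leq2^{-m}\sqrt N$.
\item[(b)] Call a configuration \emph{regular} if each ball of radius $r$ contains at most $M$ particles, and each ball of radius $s\in\{2r,4r,8r,\dots\}$, $s\leq2d$, contains at most $C_hNs^d+4\log^2\e$ particles. With probability $1-o(1)$, $\eta_t$ is regular for all $t\leq T$.
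\end{enumerate}
\end{Theorem}

The next statement solves problem (ii).

\begin{Theorem}\label{th:av}
For all small $h$ there is $v:[0,T]\to\X$ with $\sup_t\|v_t-u_t\|\leq Ch$ such that $N^{-1}\eta_t\to v_t$ for each $t\leq T$. The expected number of primary reactions in any one step is at most $(Ch+o(1))N$. The same bound holds for the expected total number of deleted particles, those deleted at time zero included.
\end{Theorem}

Problem (iii) is solved by a Lyapunov-type estimate.

\begin{Theorem}\label{th:lyap}
For all small $h$ the processes $\gamma$ and $\eta$ can be coupled so that
\[
\limsup_{\e\to0}\Pb\Big(\sup_{t\leq T}\|\gamma_t-\eta_t\|_{\mathrm{TV}}>\theta N\Big)\leq\frac{Ch}{\theta},\qquad\theta>0 .
\]
\end{Theorem}

\subsection{The kinetic limit}
We come to the main result.

\begin{Theorem}\label{th:main}
Let $d\geq3$, assume (D), (R) and (I), and let $u$ solve \eqref{eq:RD} with $Q$ given by \eqref{eq:Qminus} and \eqref{eq:Qplus}. Then for every $T>0$ and $\varphi\in C_b(\T\times I)$,
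\[
\sup_{t\leq T}\big|N^{-1}\langle\varphi,\gamma_t\rangle-\langle\varphi,u_t\rangle\big|\longrightarrow0\quad\text{in probability as }\e\to0 .
\]
Moreover, chaos propagates: for all $t$ and $n$, the $n$-th factorial moment measure of $\gamma_t$, divided by $N^n$, converges weakly to $u_t^{\otimes n}$.
\end{Theorem}

\begin{Example}
\begin{enumerate}
\item Consider $A+B\rightleftharpoons C$ with binding kernel $V$, unbinding rate $\kappa$ and unbinding distribution $\beta$. Then
\[
Q_C=-Q_A=-Q_B=k_{\rm on}u_Au_B-k_{\rm off}u_C,\qquad k_{\rm on}=\int V\psi_{AB}\,dz,\quad k_{\rm off}=\kappa\int\psi_{AB}\,d\beta .
\]
If $\beta$ is proportional to $V\,dz$, diffusion reduces both rates by the same factor. For $d=3$, $V=\lambda\one_{\{|z|\leq1\}}$ and $D=D_A+D_B$ we recover the formula of \cite{Doi76,EC09},
\[
k_{\rm on}=4\pi D\Big(1-\sqrt{D/\lambda}\,\tanh\sqrt{\lambda/D}\Big).
\]
\item For $A\rightleftharpoons2A$ the limit is the Fisher--KPP equation
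\[
\partial_tu=D_A\Delta u+\Big(\kappa\int\psi_{AA}\,d\beta\Big)u-\tfrac12K_{AA}u^2 .
\]
\item For the network $A+B\to C+D$, $C+D\to E$, the limit contains the additional reaction $A+B\to E$, with constant $\int V_{AB}\psi_{AB}(1-\psi_{CD})\,dz$. So diffusion changes the network itself, an effect of the kind predicted in \cite{GS13}.
\end{enumerate}
\end{Example}

\begin{Remark}
The theorem does not cover $d=2$, unbounded rates, instantaneous reaction on contact, or reactions with three or more products. We obtain no rate of convergence.
\end{Remark}

\section{Proof: Theorem \ref{th:pde}}
The contraction principle gives a unique maximal solution on some interval $[0,T_*)$. It is non-negative, because $Q(u)+cu\geq0$ on bounded sets of non-negative $u$ when $c$ is large. Suppose that $T_*<\infty$. In this section constants may depend on $T_*$.

Add a component $u_*$ with $u_*(0)=0$, $D_*=D_-$ and
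\[
\partial_tu_*=D_*\Delta u_*+\overline\kappa u_*+\sum_{l\in I}\big(\overline\kappa u_l-Q_l(u)\big).
\]
By \eqref{eq:mass}, $u_*\geq0$. Summing over $I\cup\{*\}$, put $S=\sum_iu_i$ and $w_t=\int_0^te^{-\overline\kappa s}\sum_iD_iu_i(s)\,ds$. Then $\partial_tS=\Delta\sum_iD_iu_i+\overline\kappa S$, and therefore
\begin{equation}\label{eq:w}
e^{-\overline\kappa t}S_t=S_0+\Delta w_t,\qquad\partial_tw=a\,(\Delta w+S_0),
\end{equation}
with a measurable coefficient $a\in[D_-,D_+]$. In particular $w$ belongs locally to the parabolic Sobolev space $W^{2,1}_{d+1}$, and $0\leq w_t\leq D_+t\|S_0\|_\infty$ by the maximum principle.

We use the theorem of Krylov and Safonov \cite{KS81}. It states that a bounded $W^{2,1}_{d+1}$ solution of a uniformly parabolic equation in non-divergence form, with measurable coefficients and bounded source, satisfies an interior H\"older estimate. The exponent and the constant depend only on the dimension, the ellipticity, these two bounds and the distance to the parabolic boundary. Thus $w_t$ is bounded in $C^\alpha(\T)$ for $T_*/2\leq t<T_*$, with some $\alpha\in(0,1)$.

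Since $T_*$ is maximal, there are times $t\uparrow T_*$ with $U:=\|S_t\|_\infty=\sup_{s\leq t}\|S_s\|_\infty\to\infty$. Up to such a time, the absolute values of the reaction terms sum to at most $CU^2$. The gradient of the kernel of $e^{sD_i\Delta}$ is bounded by $Cs^{-1/2}$ times the kernel of $e^{2sD_+\Delta}$. Duhamel's formula on $[t-U^{-1},t]$ therefore gives $\|\nabla S_t\|_\infty\leq CU^{3/2}$. Mollifying the first identity in \eqref{eq:w} at a small scale $\rho$, we get
\[
U\leq C(1+\rho^{\alpha-2})+C\rho\,U^{3/2}.
\]
The choice $\rho=(2C)^{-1}U^{-1/2}$ yields $U\leq C'U^{1-\alpha/2}$, a contradiction. \qed

\section{Proof: Theorem \ref{th:ruelle}}

\subsection{Domination by free motion}
Consider one step, shift time so that it starts at zero, and let it run until time $2h$ without applying rule (c). Suppose that initially $k^{(n)}\leq A^n$ for $n\leq n_0$, where $1\leq A\leq C_h$.

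The step can be constructed as follows. Give each initial particle a Brownian path on $[0,2h]$. Given these paths, let each particle and each pair \emph{propose} reactions at the rates of $L_\e$, by independent Poisson processes. The two reactants of a bimolecular proposal are ordered at random. A proposal is a triple $\omega=(s,x,\xi)$, where $s$ is its time and $x$ is the position of the first reactant. The mark $\xi$ is $(i,i',j',z)$ or $(i,j,i',j',z)$, and the products are $(x,i')$ and $(x+\e z,j')$. On marks with $i,j\in J$ define the finite measure
\[
\Lambda(d\xi)=\kappa_i^{i'j'}\beta_i^{i'j'}(dz),\qquad\text{respectively}\qquad\Lambda(d\xi)=\tfrac12V_{ij}^{i'j'}(z)\,dz .
\]
Attach to each proposal an independent history of the family it would create. Finally, go through the proposals in the order of time, and accept those whose reactants have not been used before.

A \emph{unit} is either an initial particle with its path, or a proposal with its family history. At any time a unit has at most two \emph{members}: the particle itself, or the current members of the family. Units are \emph{disjoint} if they involve no common initial particle. At each time, $\eta_t$ consists of the members of pairwise disjoint units.

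Define a measure $\lambda$ on units as $A^2$ times the sum of two parts. The first is the law of a Brownian path started from $dx$, summed over the species in $J$. The second is $ds\,dx\,\Lambda(d\xi)$ times the law of the family history. The measure $\lambda$ is invariant under translations of $\T$, and its total mass satisfies $|\lambda|\leq C_h$.

\begin{Lemma}\label{lem:units}
For $2n\leq n_0$ and $F\geq0$,
\[
\E\sum_{U_1,\dots,U_n\ \mathrm{pairwise\ disjoint}}F(U_1,\dots,U_n)\leq N^n\int F\,d\lambda^{\otimes n}.
\]
\end{Lemma}
\begin{proof}
Fix the kind of each unit. The sum runs over tuples of at most $2n$ distinct initial particles. Given these particles, the paths and proposals that make up different units are independent. By the Ruelle bound we may replace the intensity of the tuple by a product of copies of $AN\,dp$. Lebesgue measure is invariant for the free motion. A bimolecular proposal thus has intensity at most
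\[
A^2N^2\,\frac1{2\e^2}V_{ij}^{i'j'}\Big(\frac{y-x}\e\Big)\,ds\,dx\,dy=A^2N\,ds\,dx\,\Lambda(d\xi),
\]
by \eqref{eq:N}. The other two kinds of unit are immediate.
\end{proof}

We record a consequence for later use. Let $\Sigma$ be the sum of $G(X-Y)$ over all primary reactions of the step, all their products $X$, and all particles $Y$ outside the new family, with positions taken just after the reaction. Lemma \ref{lem:units} with $n=2$, translation invariance and \eqref{eq:G} give
\begin{equation}\label{eq:birth}
\E\Sigma\leq4N^2|\lambda|^2\int_\T G\,dx\leq C_h\delta^2N .
\end{equation}

\subsection{The Ruelle bound}
As long as a family has two members, their relative position is a time-changed Brownian motion on $\T$. It starts at a point $w_0$ with $|w_0|\leq\e$, and its diffusivity lies in $[2D_-,2D_+]$. Its expected occupation measure up to age $h$ therefore has a density of at most $C|w-w_0|^{2-d}$.

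Under $\lambda$ the time of birth is distributed according to Lebesgue measure. Hence, under $N\lambda$, the positions $(x,y)$ of two members of one family at time $h$ have intensity at most
\[
C_hN\int|y-x-\e z|^{2-d}\,\Lambda(d\xi)\,dx\,dy .
\]
Integrating over $|y-x|<\sqrt\e$ shows that
\begin{equation}\label{eq:twins}
\E\,\#\{\text{families whose members are closer than }\sqrt\e\text{ at time }h\}\leq C_h\e N .
\end{equation}
For $|y-x|\geq\sqrt\e$ the intensity is at most $C_hN^{3/2}\,dx\,dy$. By translation invariance, single members have intensity at most $2|\lambda|N\,dx$.

Now consider $n$ distinct particles which survive rule (c). Their units partition them into $n-2j$ singletons and $j$ pairs, and there are at most $n^{2j}/j!$ such partitions. By Lemma \ref{lem:units}, the new correlation functions satisfy
\[
k^{(n)}\leq C_h^n\sum_{j\geq0}\frac{(n^2N^{-1/2})^j}{j!}\leq(eC_h)^n,\qquad n\leq\min\{n_0/2,\sqrt N\}.
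\]
Assertion (a) follows from (I) by induction over the $T/h$ steps.

\subsection{Regularity}
It suffices to treat one step. Call a configuration \emph{crowded} if it violates one of the bounds in (b) when the radius of the ball is doubled and the bound is kept. We first estimate the probability of this event at a fixed time $t\leq2h$.

There is a collection of at most $Cs^{-d}$ balls of radius $3s$ such that each ball of radius $2s$ lies in one of them. The units with a member in a given ball of radius $3s$ have $\lambda$-measure at most $C|\lambda|s^d$. If that ball contains more than $b$ particles, then it meets more than $b/2$ pairwise disjoint units. By Lemma \ref{lem:units} and Markov's inequality, this has probability at most
\[
\frac{(C|\lambda|Ns^d)^n}{\frac b2(\frac b2-1)\cdots(\frac b2-n+1)},\qquad n\leq\min\{b/2,n_0/2\}.
\]
For $s=r$ and $b=M$ take $n=3d$, which gives $C_h\e^{3d}$. For $b=C_hNs^d+4\log^2\e$ take $n=\lfloor\log^2\e\rfloor\leq b/4$. This gives at most $e^{-n}$ if the constant in (b) is large enough. Since $r^{-d}=\e^{1-d}$, we obtain
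\begin{equation}\label{eq:crowded}
\Pb(\eta_t\text{ is crowded})\leq C_h\e^{2d+1},\qquad t\leq2h .
\end{equation}

Let $\sigma$ be the first time at which $\eta_t$ is not regular. Balls are closed and paths are right continuous, so $\eta_\sigma$ is not regular. By \eqref{eq:crowded}, $\Pb(\sigma=0)\to0$. On $\{0<\sigma\leq h\}$ we have $|\eta_\sigma|\leq C_hN$, because a reaction adds at most one particle. The total reaction rate is then at most $C_hN^2\e^{-2}=C_h\e^{2-2d}$. So, with conditional probability at least $\frac12$, no reaction occurs during $[\sigma,\sigma+\e^{2d}]$ and no particle moves by more than $r$. In that case the configuration is crowded throughout this interval. Therefore
\[
\Pb(0<\sigma\leq h)\leq2\e^{-2d}\int_0^{2h}\Pb(\eta_t\text{ is crowded})\,dt\leq C_h\e .
\]
This proves (b). \qed

\section{Proof: Theorem \ref{th:av}}
Within a step the fresh particles form a Markov process, which we call the \emph{loss process}. A particle is removed at rate $\kappa_i$, and a pair is removed at rate $\e^{-2}V_{ij}((y-x)/\e)$. We first average its hierarchy. Then we add the families and iterate over the steps. All limits are taken along an arbitrary sequence $\e\to0$.

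\subsection{The fast semigroup}
Let $p=(p_1,\dots,p_n)\in(\T\times J)^n$. Let $X^1,\dots,X^n$ be independent Brownian motions started from $x_1,\dots,x_n$ with diffusivities $D_{i_a}$, and write $p(t)=((X^a_t,i_a))_{a\leq n}$. Define
\begin{align*}
(S_\e(t)k)(p)&=\E\Big[k(p(t))\exp\Big(-t\sum_a\kappa_{i_a}-\frac1{\e^2}\sum_{a<b}\int_0^tV_{i_ai_b}\Big(\frac{X^b_s-X^a_s}{\e}\Big)ds\Big)\Big],\\
(B_\e k)(p)&=\sum_{a=1}^n\sum_{j\in J}\int V_{i_aj}(z)\,k\big(p,(x_a+\e z,j)\big)\,dz .
\end{align*}
The operators $S_\e(t)$ are symmetric, positive, and contractive on $L^\infty$. Their averaged counterparts are $S_0(t)$, defined by omitting the terms with $V$, and
\[
(\overline Bk)(p)=\sum_{a=1}^n\sum_{j\in J}K_{i_aj}\,k\big(p,(x_a,j)\big).
\]

The correlation functions of the loss process satisfy
\begin{equation}\label{eq:hier}
k_t=S_\e(t)k_0-\int_0^tS_\e(t-s)B_\e k_s\,ds .
\end{equation}
To see this, fix $n$ initial particles and a bounded function $F$. Evaluate $S_\e(t-s)F$ at their positions at time $s$, and multiply by the indicator that all of them are present. The drift of this process comes only from reactions with the other particles. Sum over all $n$-tuples, take expectations, and use $N\e^{d-2}=1$ and the symmetry of $S_\e$.

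For $t>0$ we use the right-hand side of \eqref{eq:hier} as an everywhere defined version of $k_t$. Discarding the negative term gives the a priori bound
\begin{equation}\label{eq:apriori}
\|k_t^{(n)}\|_\infty\leq\|k_0^{(n)}\|_\infty .
\end{equation}

\begin{Lemma}\label{lem:fast}
Let $t>0$, and let $F_\e$ be uniformly bounded with $F_\e\to F$ weakly$^*$. Suppose that the positions in $p$ are pairwise distinct. Then, for functions of $n$ and of $n+1$ particles respectively,
\begin{align*}
(S_\e(t)F_\e)(p)&\longrightarrow(S_0(t)F)(p),\\
(S_\e(t)F_\e)\big(p,(x_a+\e z,j)\big)&\longrightarrow\psi_{i_aj}(z)\,(S_0(t)F)\big(p,(x_a,j)\big),\qquad z\in B .
\end{align*}
In particular, $B_\e S_\e(t)F_\e\to\overline BS_0(t)F$ boundedly and almost everywhere, hence weakly$^*$.
\end{Lemma}
\begin{proof}
We prove the second limit; the first is the same without the close pair. By \eqref{eq:hit}, with probability $1-o(1)$ no pair other than $(a,n+1)$ comes within distance $\e$ before time $t$. At time $\e$ the distance of the close pair exceeds $\e^{3/4}$ with probability $1-o(1)$. By \eqref{eq:hit} again, with probability $1-o(1)$ this pair does not come within distance $\e$ during $[\e,t]$.

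Up to an error $o(1)$ we may therefore replace the factor containing $V$ by
\[
\exp\Big(-\int_0^{1/\e}V_{i_aj}(Z_s)\,ds\Big),\qquad Z_s=\e^{-1}\big(X^{n+1}_{\e^2s}-X^a_{\e^2s}\big),
\]
where the paths are lifted to $\R^d$. This factor is determined at time $\e$, and its mean tends to $\psi_{i_aj}(z)$. Apply the Markov property at time $\e$. The functions $S_0(t-\e)F_\e$ are equicontinuous and converge pointwise, hence uniformly, to $S_0(t)F$. The positions at time $\e$ converge to those of $(p,(x_a,j))$. The claim follows.
\end{proof}

\subsection{Convergence of correlation functions}
For $0\leq f_0\in\pi_J\X$ let $f$ solve
\begin{equation}\label{eq:loss}
f_t=P_tf_0-\int_0^tP_{t-s}Q^-(f_s)\,ds .
\end{equation}
The solution is global, since $0\leq f_t\leq P_tf_0$. We regard $f_t$ as a function on $\T\times J$.

\begin{Proposition}\label{prop:av}
Start the loss process from finite measures whose correlation functions satisfy $k_0^{(n)}\leq A'A^n$ for $n\leq n_\e$, where $n_\e\to\infty$. Suppose that $k_0^{(n)}\to c\,f_0^{\otimes n}$ weakly$^*$ for every $n\geq0$. Then for $t>0$, $z\in B$ and $p$ with pairwise distinct positions,
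\[
k_t(p)\to c\,f_t^{\otimes n}(p),\qquad k_t\big(p,(x_a+\e z,j)\big)\to c\,\psi_{i_aj}(z)\,f_t(x_a,j)\,f_t^{\otimes n}(p).
\]
\end{Proposition}
\begin{proof}
We may assume that $f_0\leq A$ and $c\leq A'$. Let $b=1+|J|\overline V\,\mathrm{vol}(B)$. As maps from functions of $n+1$ particles to functions of $n$ particles, $B_\e$ and $\overline B$ have norm at most $bn$. This is the Ovsyannikov-type estimate, and it is uniform in $\e$.

Iterate \eqref{eq:hier} $L$ times. For $n+L\leq n_\e$, the function $k_t^{(n)}$ equals
\begin{equation}\label{eq:dyson}
\sum_{l=0}^{L-1}(-1)^l\int_{0<s_l<\dots<s_1<t}S_\e(t-s_1)B_\e S_\e(s_1-s_2)\cdots B_\e S_\e(s_l)k_0^{(n+l)}\,ds
\end{equation}
up to a remainder. By \eqref{eq:apriori}, the remainder is everywhere bounded by
\[
A'A^{n+L}(bt)^L\binom{n+L-1}{L}\leq A'(2A)^n2^{-L},\qquad t\leq\tau:=\frac1{4Ab}.
\]
The functions $c\,f_t^{\otimes n}$ solve \eqref{eq:hier} with $S_0,\overline B$ in place of $S_\e,B_\e$. So they have the analogous expansion, with the same bound on the remainder.

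Apply Lemma \ref{lem:fast} repeatedly, from right to left, to each integrand in \eqref{eq:dyson}. By dominated convergence, each term converges at $p$ to its averaged counterpart. At $(p,(x_a+\e z,j))$ it converges to $\psi_{i_aj}(z)$ times that counterpart. Letting $\e\to0$ and then $L\to\infty$ proves the assertion for $t\leq\tau$.

By \eqref{eq:apriori}, the hypotheses hold again at time $\tau$ with the same $A$ and $A'$. Thus the argument can be repeated with the same $\tau$, and it reaches every $t$.
\end{proof}

\subsection{One step}
With $f$ as in \eqref{eq:loss}, put
\begin{equation}\label{eq:theta}
\Theta_tf_0:=f_t+\int_0^tP_{t-s}Q^+(f_s)\,ds=P_tf_0+\int_0^tP_{t-s}Q(f_s)\,ds .
\end{equation}

\begin{Lemma}\label{lem:step}
Consider one step, started at time zero, and suppose that $N^{-1}\eta_0\to f_0$. Then for $t\leq h$, before rule (c) is applied, $N^{-1}\langle\varphi,\eta_t\rangle\to\langle\varphi,\Theta_tf_0\rangle$ in $L^2$ for all $\varphi\in C_b(\T\times I)$. The expected number of primary reactions is at most $\big(Ch(\|f_0\|+\|f_0\|^2)+o(1)\big)N$.
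\end{Lemma}
\begin{proof}
By Theorem \ref{th:ruelle}(a) and Remark \ref{rem:weak}, Proposition \ref{prop:av} applies with $c=1$. Taking $n=1,2$ shows that the contribution of the fresh particles converges in $L^2$ to $\langle\varphi,f_t\rangle$.

Let $q^{(1)}$ and $q^{(2)}$ be the densities of the first two factorial moment measures of the primary reactions, with respect to $N\,ds\,dx\,\Lambda(d\xi)$ and its square. Both are bounded by $C_h$, by Lemma \ref{lem:units}. Write $\mathsf r(\omega)$ for the reactants of $\omega=(s,x,\xi)$, that is, $(x,i)$ or $((x,i),(x+\e z,j))$. Then $q^{(1)}(\omega)=k_s(\mathsf r(\omega))$. By Proposition \ref{prop:av} this converges to
\[
\overline q(\omega):=f_s(x,i),\qquad\text{respectively}\qquad\overline q(\omega):=\psi_{ij}(z)f_s(x,i)f_s(x,j).
\]
The bound on the number of primary reactions follows from (R).

Let $\omega'$ have time $s'>s$. By the Markov property, $q^{(2)}(\omega,\omega')=\widetilde k_{s'-s}(\mathsf r(\omega'))$ almost everywhere. Here $\widetilde k$ belongs to the loss process started from the reduced Palm distribution at $\mathsf r(\omega)$, weighted by $q^{(1)}(\omega)$. Its initial correlation functions are $\widetilde k_0=k_s(\,\cdot\,,\mathsf r(\omega))$. They satisfy a Ruelle bound by \eqref{eq:apriori}, and they converge almost everywhere to $\overline q(\omega)f_s^{\otimes n}$ by Proposition \ref{prop:av}. A second application of that proposition, now with $c=\overline q(\omega)$, gives
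\[
q^{(2)}(\omega,\omega')\longrightarrow\overline q(\omega)\,\overline q(\omega')\quad\text{almost everywhere}.
\]
Consequently, if $H_\e\to H$ boundedly and almost everywhere, then
\begin{equation}\label{eq:events}
N^{-1}\sum_{\omega\text{ primary}}H_\e(\omega)\longrightarrow\int H\overline q\,ds\,dx\,\Lambda(d\xi)\quad\text{in }L^2 .
\end{equation}

Let $H_\e(\omega)$ be the expected sum of $\varphi$ over the family of $\omega$ at time $t$, with $H_\e=0$ for $s>t$. Given the primary reactions, the families are independent. So their contribution to $N^{-1}\langle\varphi,\eta_t\rangle$ differs from the left-hand side of \eqref{eq:events} by at most $C_hN^{-1/2}$ in $L^2$.

With probability $1-o(1)$, a family follows the rescaled two-body problem of Section 2.2 up to age $\e$, and has reached its final species by then. At that age its members are within $o(1)$ of $x$. If there are two of them, their distance divided by $\e$ tends to infinity in probability, so by \eqref{eq:hit} a later reaction has probability $o(1)$. Hence, for $s<t$,
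\[
H_\e(\omega)\longrightarrow H(\omega)=\sum_l\nu_l(z,i',j')\,\big(e^{(t-s)D_l\Delta}\varphi(\cdot,l)\big)(x).
\]
By \eqref{eq:Qplus}, the limit in \eqref{eq:events} is $\int_0^t\langle\varphi,P_{t-s}Q^+(f_s)\rangle\,ds$.
\end{proof}

\subsection{Iteration}
Define
\[
v_0=\pi_Ju_0,\qquad v_{t_m+s}=\Theta_sv_{t_m}\quad(0\leq s<h),\qquad v_{t_{m+1}}=\pi_J\Theta_hv_{t_m}.
\]
Lemma \ref{lem:step} and \eqref{eq:twins} give $N^{-1}\eta_t\to v_t$ for all $t\leq T$, by induction on $m$.

Put $e_m=\|v_{t_m}-u_{t_m}\|$ and suppose that $e_m\leq1$. Let $f$ solve \eqref{eq:loss} with $f_0=v_{t_m}$. For $s\leq h$, both $f_s$ and $u_{t_m+s}$ are within $Ch$ of the free evolution of their initial values. Thus $\|f_s-u_{t_m+s}\|\leq e_m+Ch$. From \eqref{eq:theta} and \eqref{eq:J} we get
\[
\|\Theta_sv_{t_m}-u_{t_m+s}\|\leq e_m+Ch(e_m+h),\qquad\|(1-\pi_J)\Theta_hv_{t_m}\|\leq Ch(e_m+h).
\]
Hence $e_{m+1}\leq(1+Ch)e_m+Ch^2$, while $e_0\leq h$. For small $h$, induction gives $e_m\leq Ch\leq1$ for all $m\leq T/h$, and so $\sup_t\|v_t-u_t\|\leq Ch$.

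In particular $\|v_t\|\leq C$, and Lemma \ref{lem:step} bounds the number of primary reactions. Apply that lemma with $\varphi=\one_{\{i\notin J\}}$ and use \eqref{eq:twins}. The expected number of particles deleted at the end of a step is then at most $(Ch^2+o(1))N$. At time zero it is at most $(h+o(1))N$, by (I) and \eqref{eq:J}. Summing over the steps completes the proof. \qed

\section{Proof: Theorem \ref{th:lyap}}

\subsection{The coupling}
Let $\sigma$ be the first time at which $\eta_t$ is not regular. By Theorem \ref{th:ruelle}(b), $\Pb(\sigma\leq T)\to0$. We describe the coupling before $\sigma$. From time $\sigma$ on, the processes evolve independently.

Each particle is either \emph{shared}, in which case it belongs to both $\gamma$ and $\eta$, or \emph{private} to one of them. Initially the particles of $\eta_0$ are shared and the other particles of $\gamma_0$ are private. All particles move independently. A \emph{source} is a private particle, or a shared particle which is not fresh in $\eta$. An ordered pair $(X,Y)$ of distinct particles is \emph{critical} if $X$ is a source, $Y$ is shared, and they are not two shared members of one family.

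Put $r_1=r/(M+2)$. Whenever a critical pair $(X,Y)$ is at distance at most $\e$, we perform a \emph{separation}. The ball $B(Y,r)$ contains at most $M$ particles of $\eta$. So there is a least $j\in\{1,\dots,M+1\}$ for which the annulus $\{jr_1<|\,\cdot-Y|\leq(j+1)r_1\}$ contains none. We replace each shared particle in $B(Y,jr_1)$ by two private copies, one for each process. This is repeated until no critical pair is at distance at most $\e$. A separation changes neither $\gamma$ nor $\eta$. It lowers the number of shared particles, so separations do not accumulate.

Between separations, a shared particle can be within reaction range only of other shared particles. Moreover, two shared particles within range are either both fresh or in the same family. Hence the bimolecular reactions that involve a shared particle are the same for $\gamma$ and for $\eta$. We perform them jointly, with shared products, and we do the same for unimolecular reactions of fresh shared particles.

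Reactions among private particles take place in their own process and have private products. A unimolecular reaction of a non-fresh shared particle takes place in $\gamma$ only. Its products, and the unchanged particle in $\eta$, become private. A shared particle which is deleted from $\eta$ becomes private to $\gamma$. With these rules both processes have the correct laws.

\subsection{The Lyapunov function}
Define
\[
\V=\#\{\text{private particles}\}+4M\sum_{(X,Y)\text{ critical}}G(X-Y).
\]
Then $\|\gamma_t-\eta_t\|_{\rm TV}\leq\V_t$. The coupling does not depend on $\delta$, which we are free to choose.

\begin{Lemma}\label{lem:pot}
There is $\delta_h>0$ such that, for $\delta\leq\delta_h$ and all small $\e$, every regular $\eta$ satisfies
\begin{equation}\label{eq:pot}
\sup_{x\in\T}\sum_{Y\in\eta:\,|Y-x|\geq r_1}G^*(x-Y)\leq\frac1{4M},\qquad\sup_{x\in\T}\sum_{Y\in\eta}G^*(x-Y)\leq C .
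\end{equation}
Moreover, separations do not increase $\V$.
\end{Lemma}
\begin{proof}
By \eqref{eq:G}, the particles with $r_1\leq|Y-x|\leq r$ contribute at most $CM(\e/r_1)^{d-2}=o(1)$. For $s=2^jr\leq4\delta$ with $j\geq1$, those with $s/2<|Y-x|\leq s$ contribute at most
\[
C(\e/s)^{d-2}\big(C_hNs^d+4\log^2\e\big)\leq C_hs^2+C(\e/s)^{d-2}\log^2\e .
\]
The sum over $j$ is at most $C_h\delta^2+o(1)$. This proves the first bound. At most $M$ particles are closer than $r_1$, which gives the second.

A separation creates at most $2M$ private particles. Each is at distance at least $r_1$ from all remaining shared particles. The new critical pairs therefore add at most $4M\cdot2M\cdot(4M)^{-1}=2M$ to $\V$. The pair that caused the separation is no longer critical, and this lowers $\V$ by at least $4M$.
\end{proof}

Note that $h$ has entered only through the choice of $\delta$. The constants in \eqref{eq:pot} do not depend on it.

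Let $n_t$ be the number of sources, let $b_t$ be the number of non-fresh particles of $\eta_t$, and put
\[
\varrho_t=\sup_{x\in\T}\frac{\eta_t(B(x,\delta)\times I)}{N\delta^d}.
\]
Then $n_t\leq\V_t+b_t$ and $n_t\leq|\gamma_t|+|\eta_t|$. Apart from separations, $\V$ changes before $\sigma$ in the following ways.
\begin{enumerate}
\item \emph{Diffusion.} The two particles of a critical pair move independently. By \eqref{eq:G}, the drift is at most $C\varrho_tn_t$.
\item \emph{Bimolecular reactions among private particles or inside a shared family.} These keep the positions and do not raise the number of particles. So $\V$ does not increase.
\item \emph{Unimolecular reactions of sources.} They occur at total rate at most $\overline\kappa n_t$ and create at most three private particles each. By \eqref{eq:pot}, a new private particle raises $\V$ by at most $C$. The drift is at most $Cn_t$.
\item \emph{Joint primary reactions.} The products become sources. The critical pairs in which they come first add at most $4M\Sigma$ during a step, with $\Sigma$ as in \eqref{eq:birth}. As second entries, products that take the place of a reactant add nothing. Those emitted at a new position contribute a drift of at most
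\[
4M\overline\kappa\sum_{X\text{ source}}\ \sum_{Y\in\eta_t}G^*(X-Y)\leq Cn_t .
\]
\item \emph{Rule (c).} Each deleted particle raises $\V$ by at most $C$. Declaring particles fresh does not raise $\V$. Likewise, $\V_0$ is at most $C$ times the number of particles deleted at time zero.
\end{enumerate}

Cover $\T$ by finitely many balls of radius $\delta$. Each ball of radius $\delta$ lies in the double of one of them. Since $N^{-1}\eta_t\to v_t$ and $\|v_t\|\leq C$, there is a constant $K$, independent of $h$ and $\delta$, such that $\Pb(\varrho_t>K)\to0$ for every $t$. On $\{t<\sigma\}$ we have $\varrho_t\leq C_h\delta^{-d}$ and $|\eta_t|\leq C_hN$. Also $\E|\gamma_t|^2\leq CN^2$. By the Cauchy--Schwarz inequality and dominated convergence,
\begin{equation}\label{eq:excess}
\E\int_0^{T\wedge\sigma}(\varrho_t-K)_+\,n_t\,dt=o(N).
\end{equation}

The total drift in items 1--4 is at most
\[
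C(1+\varrho_t)n_t\leq C(\V_t+b_t)+C(\varrho_t-K)_+\,n_t .
\]
Let $\mathsf D$ be the total number of deleted particles and $\Sigma_T$ the sum of $\Sigma$ over all steps. Put $W_t=\V_t\one_{\{t<\sigma\}}$. It\^o's formula, localization and Fatou's lemma give, for every stopping time $\tau\leq T$,
\[
\E\big[e^{-C\tau}W_\tau\big]\leq C\,\E\Big[\mathsf D+\Sigma_T+\int_0^{T\wedge\sigma}\big(b_t+(\varrho_t-K)_+\,n_t\big)dt\Big].
\]
The number $b_t$ is at most twice the number of primary reactions in the current step. By Theorem \ref{th:av}, \eqref{eq:birth} and \eqref{eq:excess}, the right-hand side is at most $(Ch+C_h\delta^2+o(1))N$.

Choose $\delta\leq\delta_h$ with $C_h\delta^2\leq h$. Let $\tau$ be the first time at which $W_t\geq\theta N$, or $T$ if there is none. Then
\[
\Pb\Big(\sup_{t\leq T}W_t>\theta N\Big)\leq\frac{Ch}\theta+o(1).
\]
Since $\Pb(\sigma\leq T)\to0$, the theorem follows. \qed

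\section{Proof: Theorem \ref{th:main}}
First let $\sup_i\|\varphi(\cdot,i)\|_{C^2}\leq1$, and fix a step. For $t\in[t_m,t_{m+1})$, compare $\langle\varphi,\eta_t\rangle$ with the sum of $\varphi$ over the free paths of Section 5.1. The difference is at most four times the number of primary reactions. By \eqref{eq:events}, this number is at most $ChN$ with probability $1-o(1)$.

During the step, the sum over the free paths changes by a drift of at most $Ch|\eta_{t_m}|$ and by a martingale of variance at most $C_hN$. Moreover $N^{-1}\eta_{t_m}\to v_{t_m}$, $\|v_{t_m}-u_{t_m}\|\leq Ch$, and $t\mapsto\langle\varphi,u_t\rangle$ is Lipschitz. There are finitely many steps, so Doob's inequality gives
\[
\Pb\Big(\sup_{t\leq T}\big|N^{-1}\langle\varphi,\eta_t\rangle-\langle\varphi,u_t\rangle\big|>Ch\Big)\longrightarrow0 .
\]
Theorem \ref{th:lyap} with $\theta=\sqrt h$ now yields
\[
\limsup_{\e\to0}\Pb\Big(\sup_{t\leq T}\big|N^{-1}\langle\varphi,\gamma_t\rangle-\langle\varphi,u_t\rangle\big|>Ch+\sqrt h\Big)\leq C\sqrt h .
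\]
The law of $\gamma$ does not depend on $h$. Letting $h\to0$ proves the first assertion for these $\varphi$.

This class of test functions contains $\one_{\{i\notin J'\}}$ for every finite $J'\subset I$, and $\sup_{t\leq T}\|(1-\pi_{J'})u_t\|\to0$ as $J'\uparrow I$. A general $\varphi\in C_b(\T\times I)$ is therefore handled by uniform approximation on $\T\times J'$.

Finally, all moments of $N^{-1}|\gamma_t|$ are bounded. Hence $\E(N^{-1}\gamma_t)^{\otimes n}$ converges weakly to $u_t^{\otimes n}$, and its diagonal terms have total mass $O(N^{-1})$. This proves the second assertion. \qed

\end{document}
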